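\documentclass[10pt]{amsart}
\usepackage[letterpaper,centering,text={5.5in,8.5in}]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\Utrop}{U^{\mathrm{trop}}(\Z)}
\newcommand{\Tlog}{T^{\mathrm{log}}}
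\DeclareMathOperator{\lead}{lead}
\DeclareMathOperator{\tr}{tr}

\title{On the Symplectic Cohomology Ring of Log Calabi--Yau Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This article computes the degree-zero symplectic cohomology ring of a smooth affine variety, of any dimension, that carries a volume form with logarithmic poles. We construct a basis indexed by integral tropical points, and show that the structure constants are non-negative integers counting meromorphic disks. For positive log Calabi--Yau pairs with maximal boundary, and for affine log Calabi--Yau varieties containing a torus, we identify the ring with the mirror algebra of Gross--Siebert and the basis with its theta functions, as predicted by Gross--Hacking--Keel. We also prove the non-degeneracy statement in the Frobenius structure conjecture for such pairs.
\end{abstract}

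\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

An affine log Calabi--Yau variety $U$ gives rise to two commutative rings. One is the degree-zero symplectic cohomology $SH^0(U)$, whose product counts solutions of Floer's equation on a pair of pants. The other is the mirror algebra, which has a basis of theta functions and a product defined by enumerative algebraic geometry \cite{ghk,gs-intrinsic,ky,kwy}. Both are supposed to be the ring of functions on the mirror of $U$, and Gross--Hacking--Keel conjectured that they coincide. This article proves the conjecture for positive log Calabi--Yau pairs with maximal boundary, in every dimension.

We begin with the class of varieties to be considered.

\begin{definition}
\label{def:pair}
A \emph{positive pair} is a smooth connected complex projective variety $Y$ of dimension $n\geq1$ with a simple normal crossings divisor $D=D_1+\dots+D_d$, such that some combination $A=\sum\kappa_iD_i$ with all $\kappa_i>0$ is ample, and each $D_I=\bigcap_{i\in I}D_i$ is connected or empty. A \emph{log volume form} is a nowhere vanishing algebraic $n$-form $\Omega$ on $U=Y\setminus D$ with at most simple poles. Thus $\operatorname{div}\Omega+D=\sum a_iD_i$ with $a_i\geq0$. The pair is \emph{log Calabi--Yau} if all $a_i$ vanish, and has \emph{maximal boundary} if some $D_I$ is a point.
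\end{definition}

Every smooth connected affine variety is the interior of a positive pair. Connectedness of the $D_I$ is achieved by blowing up strata, which preserves the other conditions. The form $\Omega$ determines a $\Z$-grading of $SH^*(U)$. It also determines the set $\Utrop$ of vectors $p\in\Z_{\geq0}^d$ whose support $I$ satisfies $D_I\neq\emptyset$ and $a_i=0$ for all $i\in I$.

Pascaleff \cite[Theorem 1.2]{pascaleff} proved that for log Calabi--Yau surfaces with maximal boundary, $SH^0(U)$ has a basis indexed by $\Utrop$. In higher dimensions, Ganatra--Pomerleano \cite{gp-pss,gp} constructed a spectral sequence converging to $SH^*(U)$. Pomerleano \cite{pomerleano} showed that for log Calabi--Yau pairs it degenerates in degree zero, and constructed a distinguished basis in characteristic zero. This determines the associated graded ring of $SH^0(U)$; the comparison of the ring itself with the mirror algebra is posed as a problem in \cite[\S1.3]{pomerleano}. For surfaces, an isomorphism of rings can be extracted from homological mirror symmetry \cite{hacking-keating,varolgunes,lai-zhou}, as explained by Budur \cite{budur}. Budur also constructs a third ring from the formal loop space of $U$. He identifies it with the mirror algebra when its spectrum is smooth and the curve class parameters are set to one, and he conjectures that it equals $SH^0(U)$ in all dimensions.

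To state the results, let $\Gamma=H_2(Y;\Z)/\text{torsion}$. Our coefficient ring $R$ is any integral domain with a homomorphism $\Gamma\to R^\times$, written $\beta\mapsto q^\beta$. Examples are $\Z[\Gamma]$, and any field with $q^\beta=1$. For a tuple $\bp=(p_1,\dots,p_k)$ in $\Utrop$, let $\eta(\bp;\beta)$ be the number of maps $f:\PP^1\to Y$ of class $\beta$ such that
\begin{equation}
\label{eq:naive}
f^*D_i=\sum_jp_{j,i}\,[z_j]\quad\text{for all }i,\qquad f(\infty)=y,
\end{equation}
where $z_1,\dots,z_k\in\CC$ and $y\in U$ are fixed general points. These are the naive counts of Keel--Yu \cite{ky}.

\begin{theorem}
\label{thm:main}
Let $(Y,D)$ be a positive pair with a log volume form. Then $SH^0(U;R)$ is a free $R$-module with a basis $\{\theta_p\mid p\in\Utrop\}$, such that $\theta_0=1$ and
\begin{equation}
\label{eq:product}
\theta_{p_1}\cdots\theta_{p_k}=\sum_{r,\beta}N_{\bp}^{r,\beta}\,q^\beta\,\theta_r .
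\end{equation}
The sum is finite and involves only effective classes $\beta$. The coefficients are the non-negative integers of Proposition~\ref{prop:collision}, and $N_\bp^{0,\beta}=\eta(\bp;\beta)$.
\end{theorem}

\begin{theorem}
\label{thm:mirror}
Suppose that $(Y,D)$ is a positive log Calabi--Yau pair with maximal boundary, or that it is a positive pair whose interior is a log Calabi--Yau variety containing an open torus, as in \cite{ky}. Then the map taking each theta function $\vartheta_p$ to $\theta_p$ is an isomorphism of $\Q[\Gamma]$-algebras from the Gross--Siebert mirror algebra of $(Y,D)$ to $SH^0(U;\Q[\Gamma])$.
\end{theorem}

In particular, the punctured Gromov--Witten invariants that define the mirror algebra of such a pair are non-negative integers, and the isomorphism holds over $\Z[\Gamma]$. The passage from the first theorem to the second uses a statement of independent interest.

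\begin{theorem}
\label{thm:nondegenerate}
For a positive log Calabi--Yau pair with maximal boundary, the bilinear form $\langle\theta_p,\theta_{p'}\rangle=\sum_\beta\eta(p,p';\beta)q^\beta$ is non-degenerate, both over $\Q[\Gamma]$ and over $\Q$ with $q^\beta=1$.
\end{theorem}

Together with work of Johnston \cite{johnston}, this proves the Frobenius structure conjecture of Gross--Hacking--Keel for these pairs: there is a unique algebra whose traces are the numbers $\eta$. Non-degeneracy was known when $U$ contains a torus \cite{ky}, and under the smoothness hypothesis of \cite[Theorem 1.9]{budur}.

Let us indicate what is not proved. When neither hypothesis of Theorem~\ref{thm:mirror} holds, Theorem~\ref{thm:main} still computes $SH^0(U)$, but we do not compare the answer with \cite{gs-intrinsic} or \cite{kwy}. We do not treat higher degrees. As in \cite{pascaleff}, the basis is defined using a particular Liouville domain, and we do not discuss its dependence on that choice.

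The proof goes as follows. The class $\theta_p$ counts Floer planes in $Y$ that meet $D$ at one point with contact order $p$, as in the log PSS map of \cite{gp-pss,pomerleano}. The difficulty is sphere bubbling inside $D$. We keep the complex structure integrable near the marked point, and regard the map there as a meromorphic map to $U$. Bubbling then appears only as a drop in the order of the pole. An argument with the volume form (Lemma~\ref{lem:rigidity}) shows that such a drop forces the leading coefficient of the limit into a proper subvariety, which generic Floer data avoid. No virtual classes are needed, and no bubbles are ever glued.

Products are computed by letting poles collide. The number of solutions that converge to a given one is a local degree, which depends only on complex geometry. Collision of poles is also the basis of Budur's product, following \cite{kv}, and he relates its constant term to rational curves; our local problem is moreover a complex-analytic analogue of the disk counts in \cite{kwy}. Section~\ref{sec:disks} gives a self-contained treatment in the form that Floer theory requires. To show that the $\theta_p$ form a basis, we test them against small Lagrangian tori, in the spirit of \cite{tonkonog}, and use the spectral sequence of \cite{gp} as an upper bound. Theorem~\ref{thm:nondegenerate} is proved by reduction modulo large primes.

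Section~\ref{sec:sh} fixes conventions, and Section~\ref{sec:construction} constructs a Liouville domain suited both to the spectral sequence and to the complex structure. Theorem~\ref{thm:main} is proved in Section~\ref{sec:product}, and the other two theorems in Section~\ref{sec:mirror}.

\section{Symplectic cohomology and holomorphic curves}
\label{sec:sh}

\subsection{Conventions}

Fix a positive pair with a log volume form. Write $J_0$ for the complex structure of $Y$, and $\Tlog=T_Y(-\log D)$. After multiplying $A$ by an integer, we may assume that $Y\subset\PP^N$ and that $A$ is cut out by the hyperplane at infinity. Thus $U$ is closed in $\CC^N$.

\begin{definition}
A \emph{type} is a vector $v\in\Z^d_{\geq0}$ whose support $I$ has $D_I\neq\emptyset$, where $D_\emptyset=Y$. Its \emph{weight} is $w(v)=\sum\kappa_iv_i$. We put $a(v)=\sum a_iv_i$, and call $v$ \emph{essential} if $a(v)=0$, that is, if $v\in\Utrop$. For a tuple of types, $w$ and $a$ denote the sums. Let $T_v$ be the product of the $\CC^\times$-bundles associated to $\mathcal O(D_i)$, $i\in I$, over the open stratum $D_I^\circ$. It is smooth and connected of dimension $n$, and $T_0=U$.
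\end{definition}

Our signs are those of \cite{pascaleff,seidel}. Let $s_A$ be the section defining $A$. A positively curved metric on $\mathcal O(A)$ gives $\phi=-\frac1{2\pi}\log\|s_A\|$, $\lambda=d^c\phi$, and a K\"ahler form $\omega$ on $Y$ extending $d\lambda$. If $u:\Sigma\to Y$ is a compact surface with boundary in $U$, then
\begin{equation}
\label{eq:stokes}
\int_\Sigma u^*\omega=u\cdot A+\int_{\partial\Sigma}u^*\lambda .
\end{equation}
The action of a loop $x$ in $U$, for a Hamiltonian $G$, is $\cA(x)=-\int x^*\lambda+\int G(x)\,dt$. The Floer differential increases action.

\subsection{Floer cohomology}
\label{sec:floer}

Let $V\subset U$ be a Liouville domain for a primitive $\lambda_V=\lambda+df$, where $f$ has compact support. Attach a thin collar $\{1\leq\varrho\leq\varrho_3\}\subset U$ to $V$, on which $\lambda_V=\varrho\,\lambda_V|_{\partial V}$. Choose $1<\varrho_1<\varrho_2<\varrho_3$ and a smooth function $H:Y\to[0,\infty)$ that vanishes on $V$ and equals $h(\varrho)$ on the collar, where:
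\begin{itemize}
\item $h$ is convex and $h'>0$ on $(1,\varrho_2]$;
\item $h=\varrho-\varrho_1$ near $\varrho_2$;
\item $h$ is concave on $[\varrho_2,\varrho_3]$, and equal to a constant $h_\infty$ near $\varrho_3$.
\end{itemize}
Beyond the collar $H=h_\infty$. Put $W=V\cup\{\varrho\leq\varrho_2\}$.

For $\mu>0$ not a Reeb period, $CF^*(\mu)$ is generated by the one-periodic orbits \emph{in $W$} of a small non-degenerate perturbation of $\mu H$. To incorporate $\Gamma$, each orbit $x$ is equipped with a cap $c$, meaning a relative homology class of $2$-chains in $Y$ bounding it, and we set $(x,c+\beta)=q^\beta(x,c)$. For the domains we use, all orbits are contractible in $Y$. We have $SH^*(V;R)=\varinjlim_\mu HF^*(\mu)$. If $T$ is not a period and $\mu$ is large, the subcomplex of action $>-T$ computes the truncated group $SH^*_{<T}(V;R)$, which involves Reeb orbits of period less than $T$.

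Operations count solutions of $(du-X_K)^{0,1}=0$ on a surface $S$. Here $K$ is $H\gamma$ plus a small Hamiltonian-valued one-form, the \emph{perturbation}, where $\gamma\in\Omega^1(S)$ satisfies $d\gamma\leq0$ and has the form $\mu\,dt$ on each end. The almost complex structure $J$ depends on the point of $S$, is $\omega$-compatible, and equals $J_0$ near $D$. We call the data \emph{standard} where the perturbation is supported in the interior of $W$ and $\lambda_V\circ J=d\varrho$ near $\partial W$. Standard data define the differential, the continuation maps and the product.

Fix $\epsilon\in(0,1/4)$. Perturbations are always so small that they affect our estimates of action and energy by less than $\epsilon$. Thus orbits in $W$ have action less than $\epsilon$. If $\Sigma\subset S$ is cut out by circles $s=\text{const}$ in cylindrical regions, then
\begin{equation}
\label{eq:energy}
0\leq E(u|_\Sigma)<\int_\Sigma u^*\omega-\int_{\partial\Sigma}H(u)\gamma+\epsilon .
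\end{equation}
An orbit of $\mu H$ in $U\setminus W$ has action $\mu(h-\varrho h')$, and by concavity this is strictly greater than $-\mu\varrho_1$. The next lemma is a variant of \cite[Lemma 7.2]{as}.

\begin{lemma}
\label{lem:no-escape}
Let $u:\Sigma\to U$ be a solution for standard data, with ends asymptotic to orbits in $W$. Suppose each boundary circle of $\Sigma$ either maps to the interior of $W$, or is the positive boundary of a cylindrical region with $\gamma=\mu\,dt$ and maps to a loop outside $W$ of action $>-\mu\varrho_1$. Then $u(\Sigma)\subset W$. In particular there are no circles of the second kind.
\end{lemma}

\begin{proof}
Moving $\varrho_2$ slightly, assume that $u$ is transverse to $\partial W$. Let $\Sigma'$ be the part of $\Sigma$ mapped outside the interior of $W$. Since $(H+\varrho_1)d\gamma\leq0$,
\[
E(u|_{\Sigma'})\leq\int_{\partial\Sigma'}u^*\lambda_V-(H(u)+\varrho_1)\gamma .
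\]
Over $\partial W$ we have $H+\varrho_1=\lambda_V(X_H)$, so the integrand is $-d(\varrho\circ u)\circ j$, which is non-positive. A circle of the second kind contributes $-\cA-\mu\varrho_1<0$. Hence there are no such circles, and $u|_{\Sigma'}$ has zero energy, so it does not leave $\partial W$.
\end{proof}

\subsection{The spectral sequence}
\label{sec:gp}

By \cite[Theorem 2.13]{fmz}, a K\"ahler form in the class of $A$ can be deformed, through cohomologous symplectic forms for which all $D_I$ are symplectic, to a form $\omega'$ admitting a \emph{regularization}. This is a compatible system of tubular neighborhoods of the $D_I$ in which
\[
\omega'=\omega'|_{D_I}+\tfrac12\sum_{i\in I}d(\rho_i\alpha_i).
\]
Here $\rho_i$ is the squared norm, and $\alpha_i$ the angular connection form, of a Hermitian structure on the normal bundle of $D_i$. We use the following result in that setting.

\begin{theorem}[Ganatra--Pomerleano {\cite[Theorem 1.1 and \S2]{gp}}]
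\label{thm:gp}
There is a primitive $\lambda'$ of $\omega'|_U$, with the same residues as $\lambda$, and an exhaustion of $U$ by Liouville domains $V_1\subset V_2\subset\cdots$ for $\lambda'$, each computing $SH^*(U)$, with the following properties. The closed Reeb orbits on $\partial V_l$ form families indexed by the nonzero types $v$. They bound disks in the fibers of the tubular neighborhoods, and their periods tend to $w(v)$ as $l\to\infty$. In the limit the action filtrations define an exhaustive filtration of $SH^*(U)$ indexed by integers $j\geq0$. The weight $j$ part of the first page of the associated spectral sequence is
\[
\bigoplus_{w(v)=j}H^{*-2a(v)}(T_v).
\]
\end{theorem}

The first page only involves trajectories that remain near a single family of orbits, where the fiber disks give a continuous choice of caps. It is therefore unaffected by our twisting of the coefficients. It vanishes in negative degrees, so no differential enters degree zero. Write $F_j\subset SH^0(U;R)$ for the filtration, with $F_{-1}=0$. We obtain:

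\begin{corollary}
\label{cor:gp}
The module $F_j/F_{j-1}$ embeds in a free $R$-module whose rank is the number of essential types of weight $j$. If $j<T<j+1$ and $l$ is large, then $SH^0_{<T}(V_l;R)\to SH^0(U;R)$ is injective with image $F_j$.
\end{corollary}

\section{Meromorphic disks}
\label{sec:disks}

\subsection{Basics}

Let $\Delta\subset\CC$ be a closed disk centered at $0$. Let $\bz=(z_1,\dots,z_k)$ be distinct interior points and $\bv$ a tuple of types. A \emph{meromorphic disk} with poles $\bz$ of types $\bv$ is a holomorphic map $u:\Delta\to Y$ with $u^*D_i=\sum_jv_{j,i}[z_j]$ for all $i$. Poles of type $0$ are allowed. As a map to $\CC^N$, $u$ has a pole of order exactly $w(v_j)$ at $z_j$.

The point $u(z_j)$, together with the leading coefficients of the pulled-back sections defining the $D_i$, gives a point $\lead_j(u)\in T_{v_j}$. First-order deformations preserving $\bz$ and $\bv$ are sections of $u^*\Tlog$, and the derivative of $\lead_j$ is evaluation at $z_j$. Throughout this section we fix an upper bound $m$ for the total weight.

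\begin{lemma}
\label{lem:rigidity}
For each essential type $r$ there is a proper closed subvariety $B_r\subset T_r$, invariant under rescaling of $z$, with the following property. Let $u_\nu$ and $u$ be meromorphic disks of weight at most $m$ with a single pole at $0$, and let $u_\nu\to u$ locally uniformly away from $0$. If $u$ has type $r$ and $\lead(u)\notin B_r$, then $u_\nu$ has type $r$ for large $\nu$, and $u_\nu\to u$ as maps to $Y$.
\end{lemma}

\begin{proof}
We first reduce to finite dimensions. Let $P$ be a vector of polynomials generating the ideal of $U$. An algebraic complement to $TU$ in $U\times\CC^N$ defines a holomorphic semialgebraic retraction $\pi$ of a neighborhood onto $U$. By the \L{}ojasiewicz inequality there are $c,e>0$ such that $\pi$ is defined where $|P(x)|\leq c(1+|x|)^{-e}$, and satisfies $c|\pi(x)-x|^e\leq(1+|x|)^e|P(x)|$ there.

Let $\cJ$ be the affine variety of Laurent polynomials $g=\sum_{i=-m}^Mg_iz^i$ with $P(g)=O(z^{M-m\deg P})$. It contains the truncation of every meromorphic germ of weight at most $m$. For large $M$, the maps $\pi\circ g$ are meromorphic germs in $U$, defined on punctured disks of locally uniform radius and depending holomorphically on $g$, and $\pi\circ g-g=O(z^{m+2})$. The type and leading coefficient of a germ are determined by its expansion modulo $z^{m+2}$. Thus $\cJ$ is a finite union of constructible sets $\cJ_v$, with algebraic maps $\lead:\cJ_v\to T_v$. Define $B_r$ to be the closure of
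\[
\lead\bigl(\cJ_r\cap\overline{\cJ\setminus\cJ_r}\bigr).
\]
The truncations of $u_\nu$ converge to that of $u$, so $u_\nu$ has type $r$ for large $\nu$. The maximum principle applied to $z^{w(r)}u_\nu$ then gives convergence in $Y$.

It remains to prove that $B_r\neq T_r$. Otherwise there is an irreducible locally closed set $X\subset\cJ_v$, with $v\neq r$, such that $\overline X\cap\cJ_r$ dominates $T_r$. Resolve $\overline X$ so that the preimages of $\overline X\setminus X$ and of the closure of $\overline X\cap\cJ_r$ are divisors. Near a general point of a suitable component we find a holomorphic family of germs $u(z,b,t)$, with $(b,t)$ near $0$ in $\CC^n\times\CC$. It has type $v$ for $t\neq0$ and type $r$ for $t=0$, and $b\mapsto\lead u(\cdot,b,0)$ is a local isomorphism.

Put $G=\Omega(\partial_{b_1}u,\dots,\partial_{b_n}u)$, and define $G_i$ by replacing $\partial_{b_i}u$ with $\partial_tu$. These functions are holomorphic where $z\neq0$. They are also holomorphic where $t\neq0$, because there the type is constant, so the derivatives are sections of $u^*\Tlog$. By Hartogs' theorem they are holomorphic everywhere. Since $r$ is essential, $\Omega$ trivializes $\det\Tlog$ at $u(0,b,0)$, and so $G(0,b,0)\neq0$. Hence the vector field
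\[
\partial_t-\sum_i\frac{G_i}{G}\,\partial_{b_i}
\]
is holomorphic near the origin. By Cramer's rule it annihilates $u$. Integrating it gives $u(z,b,t)=u(z,\tilde b(z,b,t),0)$ with $\tilde b$ holomorphic. The map $(z,b)\mapsto u(z,b,0)$ pulls $D_i$ back to $r_i\{z=0\}$, so the right-hand side has type $r$ for all small $t$. This contradicts $v\neq r$.
\end{proof}

We call a pole \emph{good} if its type $r$ is essential and its leading coefficient lies outside $B_r$.

\subsection{Colliding poles}

Let $u_0$ be a germ with a good pole of type $r$ at $0$. Choose coordinates $x_1,\dots,x_n$ near $u_0(0)$ in which the branches of $D$ are coordinate hyperplanes. Relabel so that $r_i$ is the contact order with $x_i=0$ when this is a branch of $D$, and $r_i=0$ otherwise. Take $\Delta$ so small that $u_0(\Delta)$ lies in the chart.

On the Hilbert manifold of $H^{3/2}$ loops $u:\partial\Delta\to U$, the functions $\xi_i=z^{-r_i}x_i(u)$ form a chart near $u_0$, with values in
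\[
H^{3/2}(\partial\Delta,\CC^n)=\cH_+\oplus\cH_- .
\]
Here $\cH_+$ is spanned by the non-negative powers of $z$ and $\cH_-$ by the negative ones. Write $\xi=\xi_++\xi_-$. Disks in the chart with one pole of type $r$ at $0$ correspond to $\xi_-=0$.

\begin{definition}
A \emph{slice} at $u_0$ is a germ $\cS$ of smooth submanifold of the loop space, through $u_0$, with tangent space complementary to $\cH_+$. Thus $\cS$ is a graph $\xi_+=g(\xi_-)$.
\end{definition}

Let $\cZ(\bz,\bv)$ be the space of meromorphic disks with the given poles and with $H^{3/2}$ boundary values. Since $H^1$ vanishes on a disk, it is a complex Hilbert manifold with tangent space $H^0(\Delta,u^*\Tlog)$, and each $\lead_j$ is a submersion. We identify a disk with its boundary loop. A slice is \emph{generic} for $\bz$ if, near $u_0$, it meets each $\cZ(\bz,\bv)$ with $w(\bv)\leq m$ transversely, and only in disks all of whose poles are good. An intersection point is given a sign by deforming $T\cS$, through complements to $\cH_+$, to a complex subspace. It also has a class $[u]-[u_0]\in\Gamma$, since its boundary is close to that of $u_0$.

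\begin{proposition}
\label{prop:collision}
Let $\bp$ be a tuple of essential types with $w(\bp)\leq m$. There are integers $N_\bp^{r,\beta}\geq0$ with the following property. For every $u_0$ as above and every slice $\cS$, if $\bz$ is close enough to $0$ and $\cS$ is generic for $\bz$, then $N_\bp^{r,\beta}$ is the signed number of points of $\cS\cap\cZ(\bz,\bp)$ near $u_0$ of class $\beta$. Moreover:
\begin{enumerate}
\item if $N_\bp^{r,\beta}\neq0$, then $\beta$ is effective and $D_i\cdot\beta=\sum_jp_{j,i}-r_i$;
\item $N_\bp^{r,0}$ is $1$ if $r=\sum_jp_j$, and $0$ otherwise.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Compactness.} Let $\cN$ be a small closed ball about $u_0$ in the chart $\xi$. For $u\in\cZ(\bz,\bv)$, the function $\prod_j(z-z_j)^{w(v_j)}u$ is holomorphic. By the maximum principle, any sequence of such disks in $\cN$, with poles near $0$, has a subsequence converging away from the limiting poles, uniformly up to the boundary. The limit is a meromorphic disk in $\cN$, and weights can only drop.

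By Lemma~\ref{lem:rigidity} we may take $\cN$ so small that every disk in it of weight at most $m$, with a single pole at $0$, has type $r$ and lies in the coordinate chart. Consequently, for $\bz$ near $0$, all disks in $\cN\cap\cZ(\bz,\bv)$ map a fixed annulus along $\partial\Delta$ into the chart. Their $\xi_-$ is then a Cauchy integral over the inner boundary of this annulus. It follows that $\xi_-$ has relatively compact image and compact derivative, and that it tends to zero uniformly as $\bz\to0$.

\emph{Index.} Extend $u^*\Tlog$ to a bundle $\mathcal E$ on $\PP^1$ using the frame $\partial/\partial\xi_i$ on $\partial\Delta$. The value of $\Omega$ on this frame has winding number zero, so $\deg\mathcal E=-a(\bv)$. The kernel and cokernel of $d\xi_+$ on $T_u\cZ(\bz,\bv)$ are the cohomology groups of $\mathcal E(-\infty)$. Hence $\xi_+$ is Fredholm of real index $-2a(\bv)$. Requiring a leading coefficient to lie in a stratum of some $B_{v_j}$ lowers the index by at least two.

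\emph{The degree.} For $c\in\cH_+$ near $g(0)$ and $\tau\in[0,1]$, consider the equation
\begin{equation}
\label{eq:homotopy}
\xi_+=c+\tau\bigl(g(\xi_-)-g(0)\bigr).
\end{equation}
For small $\bz$ its solutions avoid $\partial\cN$. By the Sard--Smale theorem, for generic $c$ the solution spaces in $[0,1]\times\cZ(\bz,\bv)$ are regular, and all solutions have only good poles. A sequence of solutions of types $\bp$ has a subsequence along which $\xi_-$, and therefore $\xi_+$, converges. The limit is a solution, so its poles are good, and by Lemma~\ref{lem:rigidity} it has types $\bp$. We thus obtain a compact oriented cobordism between $\tau=1$ and $\tau=0$.

If $\cS$ is generic, the same compactness shows that the count at $\tau=1$ is unchanged when $c$ moves slightly away from $g(0)$. At $\tau=0$ the problem is holomorphic, so the count is non-negative, and it does not involve $g$. Applying the argument to paths of $(c,\bz)$ shows that it is independent of $c$ and $\bz$, and locally constant in $u_0$.

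The notion of slice does not depend on the chart. The slice $\xi_+=c$ for $\Delta$ induces a complex slice for any smaller disk, by restriction of holomorphic annuli, and this has the same intersections. So the count depends on neither the chart nor $\Delta$. Finally, any two good germs of type $r$ are joined by a path of such germs, because $T_r\setminus B_r$ is connected and a germ deforms to its leading term. This defines $N_\bp^{r,\beta}$.

\emph{Classes.} Let $\bz\to0$. The areas are bounded by \eqref{eq:stokes}, so by Gromov compactness $\beta$ is the class of a tree of bubbles. This gives (1). If $\beta=0$, then $r=\sum p_j$ and there are no bubbles, so for small $\bz$ the disks lie in the chart. There they are given by $\xi_i=f_i\prod_j(1-z_j/z)^{p_{j,i}}$ with $f\in\cH_+$. The map $f\mapsto\xi_+$ is linear and close to the identity, which gives (2).
\end{proof}

By (1), $w(r)+A\cdot\beta=w(\bp)$. So for given $\bp$ only finitely many of these numbers are nonzero.

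\subsection{Rational curves}

The first lemma is a form of the argument in \cite[\S3]{ky}.

\begin{lemma}
\label{lem:free}
Fix any distinct points $z_1,\dots,z_k\in\CC$. For general $y\in U$, there are only finitely many maps $f:\PP^1\to Y$ with poles $\bz$, of total weight at most $m$, and with $f(\infty)=y$. For each of them $f^*\Tlog$ is trivial and all poles are good. The number of those with types $\bp$ and class $\beta$ is $N_\bp^{0,\beta}$. In particular it is independent of $\bz$, and $N_\bp^{0,\beta}=\eta(\bp;\beta)$.
\end{lemma}

\begin{proof}
The maps of given types $\bv$ form a scheme of finite type, with tangent space $H^0(f^*\Tlog)$. Apply generic smoothness to a stratification of it. For general $y$, the sections of $f^*\Tlog$ span its fiber at $\infty$, so all its summands have non-negative degree. The total degree is $-a(\bv)\leq0$. Hence the bundle is trivial and $\bv$ is essential. At such an $f$, evaluation at $\infty$ and all the maps $\lead_j$ are \'etale. So the fiber over $y$ is finite, and the locus where some pole is not good has dimension less than $n$ and misses a general $y$.

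Now take for $u_0$ the constant disk at $y$, with the slice $\xi_+=\xi(u_0)$. Its elements are the loops near $y$ that extend holomorphically over $\PP^1\setminus\Delta$, within the chart, with value $y$ at $\infty$. For small $t$, its intersections with $\cZ(t\bz,\bv)$ are therefore exactly the rescaled curves $f(z/t)$. They are transverse because $f^*\Tlog(-\infty)$ has no cohomology. So the slice is generic, and Proposition~\ref{prop:collision} applies.
\end{proof}

Write $\eta(\bp)=\sum_\beta\eta(\bp;\beta)$.

\begin{corollary}
\label{cor:congruence}
Let $\ell$ be a prime. With $p'$ repeated $\ell$ times,
\[
\eta(p,p',\dots,p')\equiv\eta(p/\ell,p')\pmod\ell,
\]
where the right-hand side is zero if $\ell$ does not divide $p$.
\end{corollary}

\begin{proof}
Place the first pole at $0$ and the others at the $\ell$-th roots of unity. Rotation gives an action of $\Z/\ell$ on the curves being counted. The fixed curves are the maps $f(z^\ell)$, where $f$ has poles of types $p/\ell$ and $p'$ at $0$ and $1$.
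\end{proof}

\begin{lemma}
\label{lem:existence}
Let $(Y,D)$ be log Calabi--Yau with maximal boundary. For every nonzero $r\in\Utrop$ there are $p_2,\dots,p_k$ with $\eta(r,p_2,\dots,p_k)>0$.
\end{lemma}

\begin{proof}
Let $y\in U$ be very general. There is no non-constant map $f:\PP^1\setminus\{0\}\to U$ with $f(\infty)=y$. Indeed, $z\partial_zf$ would be a nonzero section of the trivial bundle $f^*\Tlog$ vanishing at $\infty$.

It follows that for \emph{every} $\bz$ and $\bv$ there are only finitely many curves with $f(\infty)=y$. To see this, write them as $y+P/Q$, where $Q=\prod(z-z_j)^{w(v_j)}$ has degree $w$ and $\deg P<w$. The possible $P$ form an affine variety. If it were infinite it would be unbounded. We could then find $P_\nu$ and $t_\nu\to\infty$ such that $t_\nu^{-w}P_\nu(t_\nu z)$ converges to some $P_\infty\neq0$. The map $y+P_\infty/z^w$ is of the kind just excluded.

Blow up strata to obtain a log Calabi--Yau pair $(\tilde Y,\tilde D)$ on which $r$ is a multiple $e$ of the type of a component $E\subset\tilde D$. Its logarithmic tangent bundle is the pullback of $\Tlog$. Since the boundary is maximal, $\tilde Y$ is rationally connected, by \cite[Proposition 19]{kx}. So there is a very free curve $f$ with $f(\infty)=y$ that meets $E$, and meets $\tilde D$ transversely at $k$ smooth points \cite[II.3, IV.3]{kollar}.

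As $-K_{\tilde Y}=\tilde D$, the deformations of $f$ form a manifold of dimension $n+k$. The map recording the poles and the value at $\infty$ has a target of the same dimension, and its fiber through $f$ is finite. It is therefore \'etale at some nearby curve $f'$. There $H^0(f'^*\Tlog(-\infty))=0$, so the degree zero bundle $f'^*\Tlog$ is trivial. Place a point of $f'^{-1}(E)$ at $0$. The curve $f'(z^e)$ has a pole of type $r$ and also pulls back $\Tlog$ to a trivial bundle. Hence it deforms to general $\bz$ and $y$.
\end{proof}

\section{Construction of the Liouville domain}
\label{sec:construction}

The form $\omega'$ of Section~\ref{sec:gp} need not tame $J_0$. In this section we transplant the domains $V_l$ into a K\"ahler model, changing periods by an arbitrarily small factor.

\subsection{Step 1: Lagrangian tori near the strata}
\label{sec:tori}

For each nonempty $D_I$, including $I=\emptyset$, choose a point of $D_I^\circ$ and coordinates centered there with $D_i=\{x_i=0\}$ for $i\in I$. Replace a local K\"ahler potential $\varphi$ by a regularized maximum of $\varphi+c\chi\log|x|$ and $\frac14|x|^2-c'$. Here $\chi$ is a cutoff function, $c$ is small and $c'$ is large. This gives a K\"ahler form $\omega$ that is Euclidean on a ball of some radius $2nb$ about each chosen point. We fix this $\omega$ from now on. For $0<\delta\leq b$, let
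\[
L_I=\{|x_i|=\delta\text{ for }i\in I,\ |x_i|=b\text{ for the other coordinates}\}\subset U .
\]
By the monotonicity lemma there is $\hbar\in(0,1)$, independent of $\delta$, such that a $J_0$-holomorphic disk in $Y$ with boundary on $L_I$ and area less than $\hbar$ stays in the ball. We take $\hbar<\pi b^2$, so that the coordinates $x_i$, $i\notin I$, are constant on such a disk. If the disk lies in $U$, it is constant. Set $\epsilon=\hbar/4$.

\subsection{Step 2: making the deformation convex}

By \emph{polar coordinates} along $D_i$ we mean a pair $\rho_i=|f_i|^2$, $\alpha_i=\operatorname{Im}(\nabla f_i/f_i)$. Here $f_i$ is a smooth section of a Hermitian line bundle with connection near $D_i$, cutting out $D_i$ transversely with the complex co-orientation. Such data put a complex structure on the normal bundle of each $D_I$.

Call a symplectic form, together with polar coordinates, \emph{convex} if each $D_I$ is symplectic and the form induced on its normal bundle tames this complex structure. A K\"ahler form with holomorphic $f_i$ is convex. So is a regularized form with its own polar coordinates.

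\begin{lemma}
\label{lem:convex}
The forms $\omega$ and $\omega'$ are joined by a path of cohomologous convex forms.
\end{lemma}

\begin{proof}
Let $\omega_\tau$, $\tau\in[0,1]$, be the deformation of Section~\ref{sec:gp}. Choose a path of polar coordinates from holomorphic ones to those of the regularization. Given $M,\delta'>0$, choose a function $g$ supported in $[0,\delta']$, with $g(\rho)=M\rho$ near $0$, $0\leq g\leq\delta'$ and $-\delta'\leq g'\leq M$. Put
\[
\tilde\omega_\tau=\omega_\tau+\sum_id\bigl(g(\rho_i)\alpha_i\bigr).
\]
The form $\sigma_i=d\rho_i\wedge\alpha_i$ is smooth, and along $D_i$ it is pulled back from an area form on the normal bundle. For fixed $M$ and $\delta'\to0$, the values of $\tilde\omega_\tau$ at points of $D_{I'}$ can accumulate only at forms
\begin{equation}
\label{eq:limit-form}
\omega_\tau+\sum_{i\in I}c_i\sigma_i\quad\text{at points of }D_I,\quad I\supset I',
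\end{equation}
where $0\leq c_i\leq M$, and $c_i=M$ for $i\in I'$. By compactness it suffices to check the required open conditions on these forms.

The Pfaffian of \eqref{eq:limit-form} on $TD_{I'}$ has degree one in each $c_i$, $i\in I\setminus I'$. All its coefficients are positive, because $\omega_\tau$ induces the complex orientation on every stratum. So the form is non-degenerate on $TD_{I'}$; this includes the case $I'=\emptyset$. The induced form on the normal space is $M\sum_{i\in I'}\sigma_i+Q$. The entries of $Q$ are ratios of Pfaffians, with the denominator just described and with numerators of degree at most one in each $c_i$. They are therefore bounded independently of $M$ and the $c_i$. Choosing $M$ large and then $\delta'$ small makes every $\tilde\omega_\tau$ convex.

At $\tau=0$ and $\tau=1$, scale the added term linearly to zero. The forms remain symplectic by the same computation. At $\tau=0$ they have type $(1,1)$, so they are K\"ahler and can be joined linearly to $\omega$. At $\tau=1$, both $\rho_j$ and $\alpha_j$ are pulled back under the tubular projection to $D_i$ for $i\neq j$. So the divisors remain symplectically orthogonal, and the forms are convex.
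\end{proof}

\subsection{Step 3: embedding the domain}

\begin{proposition}
\label{prop:domain}
Given $m$ and a compact set $C\subset U$, there is a Liouville domain $V\supset C$ as in Section~\ref{sec:floer}, with a ring isomorphism $SH^*(V;R)\cong SH^*(U;R)$, such that for all $j\leq m$ the group $SH^0_{<j+\epsilon}(V;R)$ maps isomorphically onto $F_j$.
\end{proposition}

\begin{proof}
Let $\omega_\tau$ now denote the path of Lemma~\ref{lem:convex}. Choose primitives $\lambda_\tau$ and functions $\phi_\tau$ on $U$, starting at $\lambda$ and $\phi$, which near each $D_I^\circ$ equal
\[
-\frac1{2\pi}\sum_{i\in I}\kappa_i\alpha_i\qquad\text{and}\qquad-\frac1{4\pi}\sum_{i\in I}\kappa_i\log\rho_i
\]
up to terms smooth on $Y$. The form $\lambda_1-\lambda'$ is closed and has no residues, so by adding closed forms on $Y$ we can make it exact. The function $\dot\phi_\tau$ is bounded, and $\dot\lambda_\tau$ is the sum of an exact form and a form $\nu_\tau$ smooth on $Y$.

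Let $Z_\tau$ be the Liouville field, and measure norms in a metric on $Y$. Up to bounded terms, $d\phi_\tau$ is a conormal covector and $\lambda_\tau$ is its rotation by the normal complex structure. Convexity therefore gives $d\phi_\tau(Z_\tau)\geq c|d\phi_\tau|^2$ near $D$, while $|d\phi_\tau|\to\infty$ at $D$.

Define the bounded vector field $X_\tau$ by $\iota_{X_\tau}\omega_\tau=-\nu_\tau$. For any $\epsilon'>0$, the function $\phi_\tau$ decreases near $D$ along the flow of $X_\tau-\epsilon'Z_\tau$. So this flow exists for $\tau\in[0,1]$. It gives an embedding $\psi:U\to U$ with $\psi^*\lambda'=e^{-\epsilon'}\lambda$ modulo exact forms. The reversed path gives $\psi'$ with $\psi'^*\lambda=e^{-\epsilon'}\lambda'$ modulo exact forms.

Take $\epsilon'$ so small that $e^{\epsilon'}(m+\epsilon)<m+1$, and that $C$ is contained in the image of a compact domain $C'$ under the time $-2\epsilon'$ flow of $Z_0$. Run the construction out to time $\tau$ and back, and then apply the time $-2(1-\tau)\epsilon'$ flow of $Z_0$. As $\tau$ varies, this is an exact isotopy from the time $-2\epsilon'$ flow to $\psi'\circ\psi$. After composing $\psi'$ with a compactly supported Hamiltonian diffeomorphism, we may thus assume $C\subset\psi'(\psi(C'))$.

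Put $V=\psi'(V_l)$ with $l$ large. Then $V\supset C$, and $V$ is isomorphic to $(V_l,e^{-\epsilon'}\lambda')$ for a suitable primitive $\lambda+df$. The embedding is isotopic to the inclusion, so it respects gradings and caps. Now apply Corollary~\ref{cor:gp} with $T=e^{\epsilon'}(j+\epsilon)$.
\end{proof}

\section{The product on symplectic cohomology}
\label{sec:product}

Until Section~\ref{sec:generators}, $V$ is any domain given by Proposition~\ref{prop:domain}, and $m$ is any bound for the weights under consideration.

\subsection{Thimbles with poles}

\begin{definition}
A \emph{thimble} is the plane $\CC$, with negative end $z=e^{-2\pi(s+it)}$, equipped with marked points $\bz$ and data $(K,J)$ as in Section~\ref{sec:floer}, such that:
\begin{enumerate}
\item near the marked points, $K=0$ and $J=J_0$;
\item on the end, the data are the standard data of $CF^*(\mu)$, where $\mu h_\infty>m+1$;
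\item elsewhere the data need not be standard, but the perturbation vanishes to infinite order along $D$.
\end{enumerate}
Let $\cM(x;\bz,\bv)$ be the space of solutions $u:\CC\to Y$ that are asymptotic to the orbit $x$ in $W$, have poles $\bz$ of types $\bv$, and otherwise avoid $D$.
\end{definition}

Near a pole the equation is the ordinary Cauchy--Riemann equation, and the contact condition is imposed by dividing coordinates by powers of $z-z_j$. So the usual Fredholm theory applies, and the linearization is a Cauchy--Riemann operator on $u^*\Tlog$. The form $\Omega$ has $a(\bv)$ zeros on the determinant of this bundle. Hence the index is
\begin{equation}
\label{eq:index}
\deg x-2a(\bv).
\end{equation}
For essential $\bv$, the determinant line of the operator is by definition the orientation line of $x$.

For generic data, and for generic paths of data, these spaces are regular and each $\lead_j$ is transverse to a stratification of $B_{v_j}$. Indeed, restrict the universal linearized operator to sections vanishing at $z_j$. An element of its cokernel vanishes on an annulus where the perturbation is unconstrained in $U$, and hence everywhere by unique continuation.

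By \eqref{eq:stokes} and \eqref{eq:energy}, a solution satisfies
\begin{equation}
\label{eq:thimble-energy}
0\leq E(u)<w(\bv)+\cA(x)+\epsilon .
\end{equation}

\subsection{Compactness}

We also consider \emph{glued surfaces}. These consist of one or two thimbles attached by long necks to the inputs of a surface with standard data. That surface is a continuation cylinder, a pair of pants, or a half-cylinder with boundary on a Lagrangian in $V$. In the last case we fix a boundary class on which $\lambda$ is non-negative, and the boundary loop plays the role of the output $x$.

\begin{lemma}
\label{lem:compactness}
Let $u_\nu$ be solutions with fixed output and total weight at most $m$, either on a convergent sequence of thimbles, or on glued surfaces whose necks become infinitely long. Marked points may collide within a fixed disk where $K=0$ and $J=J_0$. After passing to a subsequence:
\begin{enumerate}
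\item on each thimble, $u_\nu$ converges smoothly on compact sets away from the limiting marked points, to a solution whose poles have no greater weight;
\item there is a circle on the end of each thimble such that $u_\nu$ maps the part of the surface below these circles into $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
The energies are bounded, so Gromov compactness in $Y$ gives a limit $u$ on each thimble, up to bubbling.

Suppose that $u$ maps into $D$. Then it is $J_0$-holomorphic. Choose a circle on its end that avoids the bubble points. The area of $u_\nu$ above this circle has a non-negative limit, and $H=h_\infty$ on the circle. Applying \eqref{eq:stokes} to the whole surface and \eqref{eq:energy} to the rest of it gives
\[
0\leq m+\cA(x)-\mu h_\infty+2\epsilon .
\]
This is impossible, since $\cA(x)<\epsilon$ and $\mu h_\infty>m+1$.

So $u$ meets each $D_i$ in isolated points of positive multiplicity, by the similarity principle. Every bubble has positive intersection with $A$. Conservation of local intersection numbers with $A$ shows that bubbles and intersections with $D$ occur only at the limiting marked points, and that weights cannot increase. This proves (1).

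Since $u$ has finite energy, there is a sequence of circles going out along its end on which it converges to a periodic orbit $y$ in $Y$. No orbit meets $\partial W$. We claim that if $y$ is outside $W$, these circles eventually have action greater than $-\mu\varrho_1$. For $y\subset U$ this was noted in Section~\ref{sec:floer}. Otherwise $y$ is a point of $D$. Near $D$ the map $u$ is holomorphic, so by monotonicity and removal of singularities it extends over the end. It has some intersection number $e>0$ with $A$ there, and the actions tend to $\mu h_\infty+e$. This proves the claim.

Choose one such circle far out on each thimble. For large $\nu$, Lemma~\ref{lem:no-escape} applies to the part of $u_\nu$ below these circles, and gives (2).
\end{proof}

By (2), ordinary Floer compactness in $W$ applies to the rest of the surface. So the limit is a configuration broken along orbits in $W$.

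\begin{proposition}
\label{prop:classes}
For a tuple $\bp$ of essential types and generic data, the sum
\[
\sum_{\deg x=0}\ \sum_{u\in\cM(x;\bz,\bp)}\pm(x,[u])
\]
is a cocycle in $CF^0(\mu)$, supported in action $>-w(\bp)-\epsilon$. Its class $\theta_\bp\in SH^0(V;R)$ is independent of the thimble, and $\theta_\bp=\theta_{p_1}\cdots\theta_{p_k}$.
\end{proposition}

\begin{proof}
Consider a moduli space of dimension at most one with types $\bp$, possibly parametrized, in which the marked points stay distinct. Take a limit as in Lemma~\ref{lem:compactness}. A pole of the limit that is not good lowers the expected dimension by at least two, by \eqref{eq:index} and transversality to the $B_r$. So all poles of the limit are good. By Lemma~\ref{lem:rigidity} their types are $\bp$, and there is no bubbling. Thus the moduli space is compact up to ordinary breaking, which takes place away from the poles and is governed by the usual gluing theorem.

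The standard arguments now apply. One-dimensional spaces show that the sum is closed. Paths of thimbles show that its class is independent of $\bz$ and the data. Gluing to a continuation cylinder shows independence of $\mu$. Gluing two thimbles to a pair of pants produces a thimble carrying both sets of poles, which gives the product formula. The action bound is \eqref{eq:thimble-energy}.
\end{proof}

\subsection{Computation of products}

\begin{proposition}
\label{prop:product}
We have $\theta_\bp=\sum_{r,\beta}N_\bp^{r,\beta}q^\beta\theta_r$.
\end{proposition}

\begin{proof}
Take a thimble with $K=0$ and $J=J_0$ near $0$, and configurations $\bz_\nu\to0$. Choose data that are generic for every $\bz_\nu$, and also for the single marked point $0$. Fix $x$ of degree zero.

By Lemma~\ref{lem:compactness} and the dimension count above, every sequence $u_\nu\in\cM(x;\bz_\nu,\bp)$ has a subsequence converging away from $0$, without breaking, to some $u_0\in\cM(x;0,r)$ with a good pole and $w(r)\leq m$. There are finitely many such $u_0$.

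Fix one of them, and a small disk $\Delta$ about $0$. The $W^{2,2}$ solutions on $\CC\setminus\operatorname{int}\Delta$ that are close to $u_0$ and asymptotic to $x$ form a Hilbert manifold. Since $u_0$ is regular of index zero, $\xi_-$ is a local diffeomorphism from this manifold to $\cH_-$. In other words, the boundary loops form a slice $\cS$ at $u_0$. The elements of $\cM(x;\bz_\nu,\bv)$ close to $u_0$ outside $\Delta$ are exactly the points of $\cS\cap\cZ(\bz_\nu,\bv)$. By the choice of data, $\cS$ is generic for $\bz_\nu$.

To compare signs at such a solution $u$, deform the holomorphic bundle $u^*\Tlog|_\Delta$ to the trivial one, keeping the frame $\partial/\partial\xi_i$ fixed near $\partial\Delta$. Throughout the deformation, the linearized Floer operator has the same kernel and cokernel as $d\xi_+-dg\circ d\xi_-$, and the orientations of both vary continuously. At the end, the first operator is close to that of $u_0$ and the second is the identity. So the Floer sign of $u$ is its intersection sign times the Floer sign of $u_0$.

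By Proposition~\ref{prop:collision}, for large $\nu$ the solutions near $u_0$ contribute $\sum_\beta N_\bp^{r,\beta}q^\beta$ times the contribution of $u_0$ to $\theta_r$. Summing over $u_0$ and $x$ proves the formula.
\end{proof}

\subsection{Generators of symplectic cohomology}
\label{sec:generators}

Given $m$, choose the tori $L_I$ of Section~\ref{sec:tori} with $\pi\delta^2m<\epsilon$. Let $C$ be a sublevel set of $\phi$ containing them in its interior. Call $V$ \emph{adapted to $m$} if it is obtained from Proposition~\ref{prop:domain} for this $m$ and $C$.

\begin{lemma}
\label{lem:functional}
Let $V$ be adapted to $m$, and let $r$ be essential with $j=w(r)\leq m$. There is an $R$-linear map $c_r:F_j\to R$ with $c_r(\theta_r)=\pm1$, and with $c_r(\theta_p)=0$ for every other $p$ of weight at most $j$.
\end{lemma}

\begin{proof}
Let $I$ be the support of $r$. Let $d_r$ be the holomorphic disk with boundary on $L_I$ given by $x_i=\delta z^{r_i}$ for $i\in I$ and $x_i=b$ otherwise. It has area less than $\epsilon$. Let $\partial_r$ be its boundary loop, parametrized by $z=e^{-2\pi it}$. This loop has Maslov index zero with respect to $\Omega$, and $j-\epsilon<\int_{\partial_r}\lambda\leq j$ by \eqref{eq:stokes}.

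Consider half-cylinders $u:[0,\infty)\times S^1\to U$ for standard data with $\gamma=\mu\,dt$. We require that the input $x$ has action $>-j-\epsilon$, that the boundary lies on $L_I$ in the class of $\partial_r$, and that $u(0,0)=d_r(1)$. Along the boundary of the domain we take $J=J_0$ on $C$. The solutions stay in $W$ by Lemma~\ref{lem:no-escape}. They form spaces of dimension $-\deg x$, oriented by a spin structure on $L_I$. Since $H=0$ on $L_I$, their energy is less than $3\epsilon<\hbar$.

A disk bubble would lie in $U$. The part of it outside a regular sublevel set of $\phi$ slightly smaller than $C$ has area equal to the boundary integral of $d^c\phi$, which is non-positive. So the bubble lies in $C$ and is $J_0$-holomorphic, and it is constant by the choice of $\hbar$. Therefore the count of rigid half-cylinders vanishes on coboundaries. We weight a solution by $q^\beta$, where $\beta$ is the class formed by the cap of $x$, the half-cylinder and $-d_r$. For large $\mu$ this defines $c_r$ on $SH^0_{<j+\epsilon}(V;R)=F_j$.

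Let $w(p)\leq j$. Then $\theta_p\in F_j$ by Proposition~\ref{prop:classes}. By gluing and Lemma~\ref{lem:compactness}, $c_r(\theta_p)$ counts disks with one pole of type $p$ and the same boundary conditions. Scale $K$ to zero and deform $J$ to $J_0$. Throughout, the energy is less than $w(p)-j+2\epsilon<\hbar$. So there are no sphere bubbles, which have area at least one, and there are no disk bubbles, as before.

At the end we are counting $J_0$-holomorphic disks of area less than $\hbar$. These lie in the Euclidean ball, where their coordinates are monomials. There are none unless $p=r$. If $p=r$, the only one is $d_r$, and it is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V$ be adapted to $m$. We show by induction on $j\leq m$ that $\{\theta_p\mid w(p)\leq j\}$ is a basis of $F_j$. Let $e$ be the number of essential types of weight $j$. By induction, the maps $c_r$ with $w(r)=j$ vanish on $F_{j-1}$. They define a map $F_j/F_{j-1}\to R^e$ that takes the $\theta_p$ of weight $j$ to a basis. By Corollary~\ref{cor:gp} the source is torsion-free of rank at most $e$. So this surjection is an isomorphism, which completes the induction.

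It remains to treat all weights with a single domain. Let $m_0=\max_i\kappa_i$, let $V$ be adapted to some $m\geq m_0$, and let $G_j$ be the span of the resulting $\theta_p$ with $w(p)\leq j$. Propositions~\ref{prop:classes} and~\ref{prop:product} give \eqref{eq:product}. By Proposition~\ref{prop:collision}, $G$ is a multiplicative filtration, and $\prod_i\theta_{e_i}^{p_i}$ equals $\theta_p$ plus terms of lower weight, where the $e_i$ are the unit vectors.

Hence $G$ is the multiplicative filtration generated by the submodules $G_j=F_j$ with $j\leq m_0$. In particular it is the same for all such $V$. Comparing with a domain adapted to some $m\geq j$, we find that $G_j=F_j$ for every $j$, and that this module is free of rank $\#\{p\mid w(p)\leq j\}$. The $\theta_p$ span it, so they form a basis. Finally, a pole of type $0$ imposes no condition, so $\theta_0\theta_p=\theta_p$ for all $p$, and $\theta_0=1$. The equality $N_\bp^{0,\beta}=\eta(\bp;\beta)$ is Lemma~\ref{lem:free}.
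\end{proof}

\section{Comparison with the mirror algebra}
\label{sec:mirror}

\subsection{The mirror algebra}

The algebra of Gross--Siebert \cite{gs-intrinsic} has a basis $\{\vartheta_p\mid p\in\Utrop\}$ and a commutative associative product $*$ with unit $\vartheta_0$. If $q^\beta\vartheta_r$ occurs in $\vartheta_p*\vartheta_{p'}$, then $\beta$ is effective and
\begin{equation}
\label{eq:balancing}
D_i\cdot\beta=p_i+p'_i-r_i .
\end{equation}
For a positive pair all products are therefore finite sums, and the algebra is defined over $\Q[\Gamma]$. Let $\tr$ denote the coefficient of $\vartheta_0$, or of $\theta_0$.

Let $(Y,D)$ be log Calabi--Yau with maximal boundary. It then satisfies Assumptions 1.1 of \cite{gs-wall}, by \S1.2 of that paper, and we may use the following two results.

First, by Johnston \cite[Theorems 1.1 and 1.4]{johnston},
\begin{equation}
\label{eq:johnston}
\tr(\vartheta_{p_1}*\dots*\vartheta_{p_k})=\sum_\beta\eta(\bp;\beta)q^\beta\qquad(k\geq2).
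\end{equation}

Second, $*$ is computed by broken lines in the canonical wall structure; see \cite[Theorems B and C]{gs-wall} and \cite[\S3]{ghs}. We recall what is needed. Let $B\subset\R^d$ be the cone complex with integral points $\Utrop$. Discard all classes whose degree with respect to $A$ exceeds a given bound. Then there are finitely many walls. They are cones of codimension one in $B$, and we include among them the codimension one cones of the complex. Each wall carries a Laurent polynomial $f$ with rational coefficients, equal to $1$ modulo nonzero effective classes.

A broken line for $p$ is a piecewise straight path coming in from infinity. Each segment carries a monomial $cq^\beta z^\zeta$ and has velocity $-\zeta$, and the first monomial is $z^p$. The path meets walls only transversely. At a wall, the monomial is multiplied by a term of $(q^{\beta'}f)^e$, where $e>0$ is the normal component of $\zeta$. Here $\beta'$ is the class of the corresponding one-dimensional stratum if the wall lies in a codimension one cone, and zero otherwise.

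The coefficient of $\vartheta_r$ in $\vartheta_p*\vartheta_{p'}$ is a sum over pairs of broken lines for $p$ and $p'$ that end at a fixed general point $x$ close to $r$ and whose final exponents add up to $r$. Each pair contributes the product of its final coefficients.

\subsection{Broken lines near a ray}

\begin{lemma}
\label{lem:broken}
Fix $p$ and $r\neq0$, and put $j=w(r)$. For all large primes $\ell$, the terms of weight at least $\ell j$ in $\vartheta_p*\vartheta_{(\ell-1)r}$ have coefficients in $\Z_{(\ell)}[\Gamma]$. If $w(r')=j$, the coefficient of $\vartheta_{\ell r'}$ is $1$ when $p=r=r'$, and $0$ otherwise.
\end{lemma}

\begin{proof}
By \eqref{eq:balancing}, these terms involve only classes with $A\cdot\beta\leq w(p)$. So they are computed from a finite set of walls that does not depend on $\ell$. Powers of the finitely many wall functions have only finitely many primes in their denominators. This proves the first claim.

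If $\vartheta_{\ell r'}$ occurs, then $\ell(r-r')$ is bounded by \eqref{eq:balancing}, so $r'=r$. Choose an open convex cone $\mathcal C\subset\R^d$ about $r$ that meets only those walls that contain $r$, and take $x\in\mathcal C$. The exponent of a broken line, viewed in $\Z^d$, changes only when a nonzero effective class is added, and by an amount bounded in terms of that class. So all exponents of a broken line for $(\ell-1)r$ are within a bounded distance of $(\ell-1)r$, and lie in $\mathcal C$ for large $\ell$. Tracing the line back from $x$, we see that it lies in $\mathcal C$.

Its first segment is parallel to $r$, and so it cannot cross any wall in $\mathcal C$. Hence the line is straight, with monomial $z^{(\ell-1)r}$. The broken line for $p$ must then have final exponent $r$. Traced back from $x$, it also crosses no wall. Thus $p=r$, and in that case there is exactly one pair, with coefficient $1$.
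\end{proof}

\subsection{Non-degeneracy of the trace}

\begin{proof}[Proof of Theorem~\ref{thm:nondegenerate}]
It suffices to treat $q^\beta=1$, since a minor that is nonzero there is nonzero in $\Q[\Gamma]$. Let $\Lambda=SH^0(U;\Z)$, with its basis and its filtration $F_j$. Let $\mathcal I\subset\Lambda$ be the radical of the form $\langle a,b\rangle=\tr(ab)$. It is an ideal. Identify $\vartheta_p$ with $\theta_p$. By \eqref{eq:johnston}, $\mathcal I\otimes\Q$ is also an ideal for $*$. We begin with three observations about primes $\ell$.

(a) Define a linear map $\Phi$ by $\Phi(\theta_{\ell p})=\theta_p$, and $\Phi(\theta_p)=0$ if $\ell\nmid p$. This imitates the standard Frobenius splitting of a torus. By Theorem~\ref{thm:main} and Corollary~\ref{cor:congruence},
\[
\langle\Phi b,\theta_{p'}\rangle\equiv\tr(b\,\theta_{p'}^\ell)\pmod\ell .
\]
So if $b\in\mathcal I\otimes\Z_{(\ell)}$, then $\Phi b$ lies in the radical modulo $\ell$.

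(b) The associated graded ring of $\Lambda/\mathcal I$ is finitely generated over $\Z$, by the classes $\theta_{e_i}$. By generic freeness it has no $\ell$-torsion for large $\ell$. The same then holds for all the groups $\Lambda/(\mathcal I+F_i)$ simultaneously. Consequently, if $b\in\mathcal I\otimes\Q$ has coefficients in $\Z_{(\ell)}$ in all weights greater than $i$, then some $b'\in\mathcal I\otimes\Z_{(\ell)}$ agrees with $b$ in those weights.

(c) For fixed $j$ and large $\ell$, an element of $F_j/\ell F_j$ that lies in the radical modulo $\ell$ is the reduction of an element of $\mathcal I\cap F_j$. This is because a nonzero minor of maximal size of the pairing on $F_j\times\Lambda$ remains nonzero modulo $\ell$.

Now suppose that $\mathcal I\neq0$. Among all basis elements that occur in elements of $\mathcal I$, choose $\theta_r$ of least weight $j$. We have $r\neq0$, since $\tr$ vanishes on $\mathcal I$. Choose $a\in\mathcal I\otimes\Q$ in which $\theta_r$ has coefficient $1$. For a large prime $\ell$, put
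\[
b=a*\theta_{(\ell-1)r}\in\mathcal I\otimes\Q .
\]
All terms of $b$ have weight less than $\ell(j+1)$. By Lemma~\ref{lem:broken} and (b), there is $b'\in\mathcal I\otimes\Z_{(\ell)}$ that agrees with $b$ in weights at least $\ell j$, and
\[
\Phi b'=\theta_r+(\text{terms of weight less than }j).
\]
By (a) and (c), $\Phi b'$ is congruent modulo $\ell$ to an element of $\mathcal I$. By the choice of $j$, the lower terms therefore vanish modulo $\ell$. Thus every integer $\langle\theta_r,\theta_p\rangle$ is divisible by all large primes, and so $\theta_r\in\mathcal I$. But then
\[
\eta(r,p_2,\dots,p_k)=\tr(\theta_r\theta_{p_2}\cdots\theta_{p_k})=0
\]
for all $p_2,\dots,p_k$. This contradicts Lemma~\ref{lem:existence}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mirror}]
Identify $\vartheta_p$ with $\theta_p$. In the first case, Theorem~\ref{thm:main} and \eqref{eq:johnston} for $k=2,3$ give
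\[
\langle\theta_{p_1}\theta_{p_2},\theta_{p_3}\rangle=\sum_\beta\eta(p_1,p_2,p_3;\beta)q^\beta=\langle\theta_{p_1}*\theta_{p_2},\theta_{p_3}\rangle
\]
for all $p_3$. By Theorem~\ref{thm:nondegenerate} the two products agree.

If $U$ contains an open torus, the algebra of Keel--Yu has traces given by $\eta$ and a non-degenerate trace form \cite[Theorem 1.2]{ky}. The same argument identifies it with $SH^0(U;\Q[\Gamma])$. It equals the Gross--Siebert algebra by \cite[Corollary 1.2]{johnston}.
\end{proof}

\end{document}
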